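\documentclass[12pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\h}{\hbar}\newcommand{\fE}{\mathfrak E}
\newcommand{\sO}{\mathcal O}\newcommand{\hO}{\widehat{\mathcal O}}
\newcommand{\sN}{\mathcal N}\newcommand{\sM}{\mathcal M}
\newcommand{\sE}{\mathcal E}\newcommand{\sW}{\mathcal W}
\newcommand{\sV}{\mathcal V}\newcommand{\sC}{\mathcal C}
\newcommand{\sP}{\mathcal P}\newcommand{\sL}{\mathcal L}
\newcommand{\sD}{\mathcal D}\newcommand{\ph}{\varphi}
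\newcommand{\shom}{\mathcal Hom}\newcommand{\muhom}{\mu hom}
\newcommand{\mP}{\mu\mathrm{Perv}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\DM}{DM}\DeclareMathOperator{\Lat}{Lat}
\DeclareMathOperator{\St}{St}\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\SSi}{SS}\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Mod}{Mod}

\begin{document}

\title{Regular holonomic DQ-modules\\ and perverse microsheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a Riemann-Hilbert correspondence for formal deformation
quantization modules on an arbitrary complex symplectic manifold. Over the
field of Puiseux series in $\h$, regular holonomic modules are equivalent to
the perverse microsheaves which locally admit a lattice. The Lagrangian
supports may have any singularities, and no $\C^\times$-action or connection
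in $\h$ is assumed.
\end{abstract}

\section*{Introduction}

A Lagrangian subvariety $\Lambda$ of a complex symplectic manifold $X$
supports two kinds of objects: holonomic modules over a formal deformation
quantization (DQ-modules, see \cite{KS12}), and perverse microsheaves, which
are topological. For $\Lambda$ smooth, regular modules are twisted local
systems \cite{DS07}. The study of DQ-modules near a smooth Lagrangian led
D'Agnolo, Guillermou and Schapira \cite{DGS} to a Riemann-Hilbert
correspondence for the ring $\sD[[\h]]$. For DQ-modules themselves and
singular $\Lambda$, a correspondence is predicted by Kontsevich and Soibelman
\cite{KoSo}, as the local form of their generalized Riemann-Hilbert
correspondence.

The closest results known to us are the following. The microlocal
correspondence of Andronikof \cite{An94} and Waschkies \cite{Wa05},
globalized by C\^ot\'e, Kuo, Nadler and Shende \cite{CKNS24}, concerns contact
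manifolds. In the symplectic setting it reaches modules with a
$\C^\times$-equivariant structure or a connection in $\h$
(cf.\ \cite{DK11}), and microsheaves which are invariant when $\h$ turns
around the origin. This excludes most microsheaves already on a cusp
(Example~\ref{ex:cusp}). Gunningham and Safronov \cite{GS23} compute the
morphisms between the quantizations of two smooth Lagrangians. Kuwagaki
\cite{Ku22} treats cotangent bundles, with analytic rather than formal
coefficients and under a summability hypothesis.

Our main result, Theorem~\ref{th:main}, is an equivalence of stacks
\[
\mP^{\rm bd}(K_X)\simeq\Mod_{\rm reg}(\sW_X^K)
\]
over the Puiseux field $K$, with no hypothesis on $X$ or on the supports. On
the left are the perverse microsheaves which locally have a lattice. On the
right are the holonomic DQ-modules which, after blowing up and ramifying,
are formally logarithmic up to the classical factors $e^{f/\h}$, where $f$ is
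the action function of the support. They are stable under subquotients and
extensions. In particular every perverse microsheaf over $\C$ is quantized,
fully faithfully after extension of scalars, by a formal DQ-module.

In suitable coordinates, a microsheaf is a family of real filtrations on a
fixed module, that is, a map to a building as in \cite{KNPS}, and a DQ-module
is a flat connection depending formally on $\h$. The irregular
Riemann-Hilbert correspondence of Mochizuki \cite{Mo11} does not apply
directly, since there is no connection in the direction of $\h$. We observe
that such a connection exists locally on a semistable model, and that its
ambiguity is removed by a choice of logarithms compatible with products.
Coefficients in $\C[[\h]]$ are handled by reduction modulo powers of $\h$, in
the spirit of \cite{DGS}. Changes of coordinates are then treated by putting
them in families, as in \cite{GKS}, and by using the connectivity of the
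complex symplectic group, as in \cite{CKNS22}.

Both the functor and the notion of regularity involve the choice of
logarithms. Our regularity agrees with that of \cite{KS08} along smooth
Lagrangians, but not at singular points (Example~\ref{ex:irr}). We do not
treat irregular modules or derived categories, and we do not compare our
functor with that of \cite{CKNS24} on equivariant objects.

In the last section we deduce that regular holonomic $\sD[[\h]]$-modules
without torsion microlocalize to DQ-modules, with the same morphisms over $K$.

\section*{Notations and conventions}

We refer to \cite{KS90} for sheaves and to \cite{KS12} for DQ-modules. The
letter $R$ stands for one of the rings $\C[[t]]$ with $t^N=\h$, and $K$ is
the union of the fields $R[1/t]$. We replace $N$ by a multiple whenever this
is convenient. Given $R$-linear stacks compatible with the extensions of $R$,
the associated $K$-linear stack is obtained by taking the inductive limit over
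$R$, inverting $t$ on morphisms, and stackifying.

We fix a $\Q$-vector subspace $\fE\subset\C$ with $\C=\Q\oplus\fE$. The map
$\exp(2\pi i\,\cdot)$ is injective on $\fE$, and every nonzero complex number
has a positive power in the group $\exp(2\pi i\fE)$. A local system is
\emph{neat} if the eigenvalues of its monodromy lie in this group. Over $R$,
eigenvalues are taken modulo $t$.

We write $f_{ij}=f_i-f_j$ for a family of functions $f_i$, and
$\sE^\ph=(\sO,d-d\ph)$.

\section{Stokes structures (after \cite{Mo11})}

Let $D$ be a normal crossing divisor in a complex manifold $Y$. Denote by
$\partial\widetilde Y$ the boundary of the real oriented blow-up along the
components of $D$, and by $T_y$ the torus above $y\in D$.

A family $\ph_1,\dots,\ph_r$ of sections of $\sO_Y(*D)$ is \emph{good} if,
at each point, every $\ph_{ij}$ is either holomorphic or a unit times a
monomial $z^{-m_{ij}}$ in the equations of $D$, where the multi-indices
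$m_{ij}\ge0$ are totally ordered. The \emph{irregular values} at $y$ are the
classes of the $\ph_i$ modulo $\sO_{Y,y}$. For $\eta\in T_y$, write
$i\le_\eta j$ if $\ph_{ij}$ is holomorphic at $y$, or if it has a pole and
$\ph_{ij}/|\ph_{ij}|$ has negative real part at $\eta$.

A \emph{Stokes structure} is a local system $L$ of finite free modules with
an atlas of local decompositions $L=\bigoplus L_i$. Changes of decomposition,
and morphisms, are required to be triangular: they have a component
$L_j\to L'_i$ at $\eta$ only if $i\le_\eta j$. Each irregular value $\ph$ at
$y$ gives a graded local system $\gr_\ph L$ on $T_y$. We call $L$ neat if
these are.

Write $i\sim_yj$ unless $\ph_{ij}$ has a pole along every component of $D$
through $y$. This is an equivalence relation, whose classes we call
\emph{clusters}. A Stokes structure $L$ on $T_y$ is filtered by the clusters.
The graded object $\gr^\flat L$ is a direct sum of Stokes structures, one for
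each cluster.

\begin{theorem}\label{th:moc}
\begin{itemize}
\item[\rm(i)] Stokes structures over $\C$ on $\partial\widetilde Y$ are
equivalent to germs along $D$ of meromorphic flat bundles whose formal
completion at each point has the form
$\bigoplus_\ph\sE^\ph\otimes(\text{regular})$. The equivalence is exact, and
commutes with pull-backs and with tensor products by regular flat bundles. If
such a decomposition exists at $y$, it exists at nearby points, and germs at
$y$ correspond to Stokes structures on $T_y$.
\item[\rm(ii)] If $L$ is neat, the corresponding flat bundle has a unique
locally free lattice $\DM(L)$ which is formally, at each point, a direct sum
of twists by the $\sE^\ph$ of logarithmic lattices whose residues have their
eigenvalues in $\fE$. The functor $\DM$ is exact, and commutes with
pull-backs and with tensor products by neat local systems.
\item[\rm(iii)] Near $y$, the formal completions along $D$ of $\DM(L)$ and
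$\DM(\gr^\flat L)$ are canonically isomorphic. This isomorphism is compatible
with morphisms, tensor products by neat local systems, pull-backs, and further
grading at nearby points.
\end{itemize}
\end{theorem}

See \cite[Chapters 2--4]{Mo11} and \cite[Chapters 11--12]{Sa13}. The lattice
in (ii) is the Deligne-Malgrange lattice for the section of $\C\to\C/\Z$ with
image $(\Q\cap[0,1))+\fE$; see \cite{Ma96} and \cite[\S5.3]{Ke11} for such
sections. It commutes with pull-backs and tensor products because $\fE$ is a
group.

\section{Deligne lattices}

Let $t$ be a holomorphic function on $Y$ such that $Y_0=\{t=0\}$ is a reduced
normal crossing divisor. Set $\hO=\varprojlim\sO_Y/t^k$. Around $y\in Y_0$ we
use coordinates $z=(z_0,\dots,z_n)$ with $t=z_0\cdots z_l$. The sheaf $\Theta$
of vector fields annihilating $t$ has the commuting basis
\[
\delta_j=z_j\partial_j-z_0\partial_0\quad(1\le j\le l),\qquad
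\delta_j=\partial_j\quad(j>l).
\]
Let $(\ph_i)$ be a good family with poles in $Y_0$ such that
\begin{equation}\label{eq:nd}
\text{if $\ph_{ij}$ has a pole at $y$, then $\delta\ph_{ij}/\ph_{ij}$ is a
unit for some $\delta\in\Theta_y$.}
\end{equation}
A general constant combination $\delta$ of the $\delta_j$ then works for all
pairs. We call these data a \emph{degeneration}. A morphism of degenerations is
a map $g\colon Y'\to Y$ with $g^*\ph_i=\ph'_i$ and with $g^*t$ a power of $t'$.

\begin{definition}\label{def:del}
Let $\sN$ be a locally free $\hO$-module of finite rank, with a flat
connection along $\Theta$ on $\sN[1/t]$. It is a \emph{Deligne lattice} at $y$
if
\[
\sN_y\otimes\C[[z]]=\textstyle\bigoplus_\ph\sN_\ph,
\]
where $\ph$ ranges over the irregular values at $y$, the module $\sN_\ph$ is
stable under all $\nabla_{\delta_j}+\delta_j\ph$, and for $j\le l$ the
eigenvalues of these operators on $\sN_\ph/(z)\sN_\ph$ lie in $\fE$.
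\end{definition}

This property is preserved by morphisms of degenerations. Set
$\mathbb A=\C[[z_1,\dots,z_n]][1/z_1\cdots z_l]$. The substitution
$z_0=t/z_1\cdots z_l$ embeds $\C[[z]]$ in $\mathbb A[[t]]$.

\begin{lemma}\label{le:formal}
Let $\sN$ and $\sN'$ be Deligne lattices at $y$.
\begin{itemize}
\item[\rm(i)] $\sN_\ph$ has a basis in which the matrix of
$\nabla_{\delta_j}+\delta_j\ph$ has entries in $R$, and vanishes for $j>l$.
\item[\rm(ii)] If $\ph-\psi$ has a pole of order $m$, then $z^m\nabla_\delta$
is bijective on $\Hom(\sN_\psi,\sN'_\ph)$.
\item[\rm(iii)] A horizontal morphism from $\sN$ to $\sN'$ with coefficients
in $\mathbb A((t))$ respects the decompositions, and its matrix in the bases of
{\rm(i)} has entries in $R[1/t]$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Taylor's formula disposes of the variables $z_j$, $j>l$. The remaining
operators commute and preserve the $(z)$-adic filtration, so that $\sN_\ph$ is
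the product of their joint generalized eigenspaces. Monomials have integral
weights, and those of weight zero are the powers of $t$. Looking at the graded
module, one sees that the eigenspaces with eigenvalues in $\fE$ add up to a free
$R$-module $\sN^0_\ph$ with $\sN_\ph=\sN_\ph^0\otimes_R\C[[z]]$.

(ii) On the graded module of the $z^m$-adic filtration, the operator is
multiplication by a unit.

(iii) The argument of (ii) remains valid after multiplying the module by a
Laurent monomial and reducing modulo $z_0$. Hence $z^m\nabla_\delta$ is
injective over $\mathbb A$, thus over $\mathbb A((t))$, and the off-diagonal
blocks vanish. Expand a diagonal block as
$\sum u_\alpha z_1^{\alpha_1}\cdots z_n^{\alpha_n}$, with $u_\alpha$ a matrix
over $R[1/t]$. If $A_j,A'_j$ are the matrices in (i), then
$\alpha_ju_\alpha+A'_ju_\alpha-u_\alpha A_j=0$. Since $\fE\cap\Z=0$, we get
$u_\alpha=0$ for $\alpha\ne0$.
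\end{proof}

\begin{lemma}\label{le:split}
Let $m$ be one of the $m_{ij}$ at $y$, and group together the irregular values
whose differences have pole order less than $m$. The resulting decomposition of
a Deligne lattice is defined over the $z^m$-adic completion of $\sO_Y$, on a
neighborhood of $y$.
\end{lemma}

\begin{proof}
This is the classical splitting argument. Take first the largest $m$. The
operator $z^m(\nabla_\delta+\delta\ph_1)$ preserves $\sN$, since it does so
formally. Write it as $z^m\delta+A$ in a basis. By \eqref{eq:nd}, the
eigenvalues of $A(y)$ separate the groups. On a neighborhood of $y$ we may thus
make $A$ block diagonal modulo $z^m$, the blocks having disjoint spectra. If the
off-diagonal part is divisible by $z^{km}$, a gauge transformation $1+z^{km}g$
makes it divisible by $z^{(k+1)m}$. Here $g$ solves a Sylvester equation, on the
same neighborhood. The limit decomposition is unique, also over $\C[[z]]$, so it
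is the required one. We repeat the argument in each block with the next $m$.
\end{proof}

\subsubsection*{Truncated Stokes structures}

Let $\partial^0\subset\partial\widetilde Y$ be the locus $\arg t=0$, and let
$T^0_y=T_y\cap\partial^0$. Formal series in $t$ do not see the Stokes
multipliers between different clusters, which leads to the next definition.

The subset $W_{ij}\subset\partial^0$ where both $i\le_\eta j$ and $i\sim_yj$
hold is locally closed. Consider the prestack on $\partial^0$ whose objects are
the families $(L_i)$ of finite free $R$-modules, with sheaves of morphisms
$\bigoplus_{i,j}\Hom(L_j,L'_i)_{W_{ij}}$. Composition is well defined because
$i\le_\eta j\le_\eta k$ and $i\sim_yk$ imply $i\sim_yj$. A \emph{truncated
Stokes structure} is an object of the associated stack.

On $T^0_y$, such an object is a direct sum of Stokes structures, one for each
cluster. Its germ above a nearby point is obtained by applying $\gr^\flat$
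there. Every Stokes structure on $\partial^0$ has a truncation.

\begin{theorem}\label{th:lat}
There is an $R$-linear functor $\Lat$ from neat truncated Stokes structures to
Deligne lattices, local on $Y_0$ and compatible with morphisms of
degenerations. For each $y$ it is an equivalence between the structures on
$T^0_y$ and the germs of Deligne lattices at $y$. Hence it is an equivalence
for germs along any compact subset of $Y_0$.
\end{theorem}

\begin{proof}
(i) Let $\overline L$ be a neat Stokes structure over $R$ on the whole torus
$T_y$. It extends above a neighborhood of $y$. Regard $\overline L/t^k$ as a
structure over $\C$, and denote by $s$ the endomorphism of
$\DM(\overline L/t^k)$ induced by $t\in R$. By exactness, this lattice is
locally free over $\sO_Y[s]/s^k$. Since $s-t$ commutes with $\Theta$,
\[
\widehat{\DM}(\overline L)=\varprojlim_k\DM(\overline L/t^k)/(s-t)
\]
is a Deligne lattice on a neighborhood of $y$.

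Now let $L$ be a neat truncated structure on $T^0_y$. As the $m_{ij}$ are
totally ordered, there is a component through $y$, say $Z=\{z_0=0\}$, along
which no $\ph_{ij}$ with $i\sim_yj$ has a pole. The orders inside a cluster do
not depend on $\arg z_0$. Hence $L$ has a neat extension $\overline L$ to $T_y$
which is a direct sum over the clusters, for instance the one which is constant
in $\arg z_0$. We set $\Lat(L)_y=\widehat{\DM}(\overline L)_y$.

\smallskip\noindent
(ii) Let $\overline L$, $\overline L{}'$ be any such extensions of $L$, $L'$.
The cluster-preserving morphisms on the fibers of $\arg t\colon T_y\to S^1$
form a local system $H$ on the circle, with stalk $\Hom(L,L')$. Its monodromy
comes from the rotation of $\arg z_0$, which acts triangularly on
$\overline L$ and $\overline L{}'$. So $H$ is neat, and its monodromy is
$\exp(2\pi iA)$ for a unique $A$ with eigenvalues in $\fE$.

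The sections $t^{-A}h$ trivialize the lattices $\DM(H/t^k)$ on the disc. These
trivializations are compatible with morphisms, tensor products and ramification
of $t$. The evaluation $H\otimes\overline L\to\overline L{}'$ is a morphism of
Stokes structures on $T_y$, and thus gives
\[
\Hom(L,L')\otimes_R\widehat{\DM}(\overline L)\to
\widehat{\DM}(\overline L{}').
\]
These maps are horizontal along $\Theta$ and compatible with composition.
Therefore $\Lat(L)_y$ is functorial in $L$, and canonically independent of
$\overline L$.

At a point $y'$ near $y$, the structure $\gr^\flat\overline L$ extends the germ
of $L$. Theorem~\ref{th:moc}~(iii) identifies $\widehat{\DM}(\overline L)_{y'}$
with $\Lat(L)_{y'}$. These identifications are transitive, and they are
functorial in $L$, as one sees by applying them to the evaluation morphism. They
glue the germs into a sheaf. The same argument, applied to the pull-back of
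$\overline L$, gives the compatibility with morphisms of degenerations.

\smallskip\noindent
(iii) We construct an inverse at $y$. By Lemmas~\ref{le:split} and
\ref{le:formal}~(iii), Deligne lattices and their morphisms decompose according
to the clusters. So we may assume that there is one cluster and, after a twist,
that no $\ph_i$ has a pole along $Z$. One has
\[
(\hO/t^k)[1/z_1\cdots z_l]=\sO_Z[1/z_1\cdots z_l][t]/t^k,
\]
and $\delta_j$ acts on this ring as $z_j\partial_j$ or $\partial_j$. Thus
$r_k(\sN)=(\sN/t^k)[1/z_1\cdots z_l]$ is a meromorphic flat bundle on $Z$, with
an action of $R/t^k$. The difference $\ph-\ph|_Z$ is nilpotent, so its
exponential is a meromorphic gauge transformation. By
Lemma~\ref{le:formal}~(i), Theorem~\ref{th:moc}~(i) applies to $r_k(\sN)$, with
the good family $(\ph_i|_Z)$. The torus of $Z$ at $y$ is $T^0_y$. By exactness,
we get in the limit a neat Stokes structure $\St(\sN)$ over $R$ on $T^0_y$.

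Take $\overline L$ constant in $\arg z_0$. The connection on
$\DM(\overline L/t^k)[1/z_1\cdots z_l]$ has no pole along $Z$. Modulo $z_0^k$,
parallel transport in $z_0$ identifies it with the pull-back of its restriction
to $Z$. Dividing by $s-t$, we find that $r_k(\Lat L)$ is this restriction. Hence
$\St\circ\Lat\simeq\mathrm{id}$.

\smallskip\noindent
(iv) It remains to show that $\St$ is fully faithful, that is, that a compatible
system $u$ of morphisms $r_k(\sN)\to r_k(\sN')$ comes from a unique morphism
$\sN\to\sN'$. Being horizontal, these morphisms are defined on a polydisc
independent of $k$. By Lemma~\ref{le:formal}~(iii), $u$ has entries in
$\C[[z]]$. A series in $\C[[z]]$ is a germ of $\hO$ exactly when, for each
$j\le l$, the coefficients of its expansion in powers of $z_j$ converge on a
fixed polydisc. We know this for $j=0$.

Let $1\le j\le l$. By Lemma~\ref{le:split}, after $z_j$-adic completion we may
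treat separately the groups of irregular values whose differences have no pole
along $z_j=0$. After a twist, no irregular value has such a pole. Modulo
$z_j^k$, the equation $\nabla_{\delta_j}u=0$ then reads $z_0\partial_0u=Au$,
with $A$ holomorphic where the $z_i$ with $1\le i\le l$, $i\ne j$, do not
vanish. A formal solution of this Fuchsian system converges on any disc on which
$A$ is holomorphic, locally uniformly in the parameters. The maximum principle
in the $z_i$ gives convergence on the whole polydisc.
\end{proof}

\section{Filtered modules}

Let $S$ be the germ at $0$ of a complex manifold of positive dimension. A
\emph{spectrum} is a monic polynomial $P\in\sO_{S,0}[\tau]$ with
$P(0,\tau)=\tau^r$. Its roots $f_1,\dots,f_r$ are multivalued functions on $S$.

\begin{definition}
A \emph{filtered module} with spectrum $P$ is a finite free $R$-module $V$ with
functions $\nu_x\colon V\to\R\cup\{-\infty\}$, continuous in $x$ near $0$, with
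the following property. Outside a nowhere dense analytic subset, there are
locally decompositions $V=\bigoplus V_i$, called \emph{splittings}, such that
\[
\nu_x(\textstyle\sum v_i)=\max\{\re f_i(x);\ v_i\ne0\}.
\]
A morphism is a linear map $u$ with $\nu'_x\circ u\le\nu_x$ for $x$ near $0$.
\end{definition}

\subsubsection*{Resolutions}

A \emph{resolution} is a projective surjective map $\pi\colon S'\to S$, with $S'$
smooth and $E=\pi^{-1}(0)$ connected, together with a simple normal crossing
divisor $D\supset E$, such that:
\begin{itemize}
\item[(a)] a finite group $G$ acts faithfully on $(S',D)$ over $S$, and
$S'/G\to S$ is bimeromorphic;
\item[(b)] the $f_i$ are holomorphic on $S'$, and the nonzero $f_{ij}$ are
locally units times monomials $z^{a_{ij}}$ in the equations of $D$, with totally
ordered $a_{ij}$.
\end{itemize}
When a filtered module is given, we also ask that it have local splittings off
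$D$. Resolutions exist by equivariant resolution of singularities. For
$e\in E$, let $T_e$ be the torus above $e$ in the real blow-up along $D$.

\begin{lemma}\label{le:sector}
A filtered module has a splitting on a sector around any $\theta\in T_e$.
\end{lemma}

\begin{proof}
We may assume that the $f_i$ are distinct. They vanish at $e$, so some
coordinate, say $z_1$, divides all the $f_{ij}$. Choose a sector which is small
in the direction of $\arg z_1$ and much smaller in the other directions, radii
included. It is fibered by arcs on which only $\arg z_1$ varies. On each arc,
each $\re f_{ij}$ vanishes at most once, and not at the ends.

Fix an arc. Suppose that we have a splitting to the left of a point $c$, and
another one near $c$. Just before $c$ they differ by a triangular automorphism.
Group the indices according to the value of $\re f_i(c)$, and factor this
automorphism into a block diagonal part and a block unipotent part. The first is
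filtered everywhere to the left of $c$, since the functions of a group only cross
at $c$. The second is filtered near $c$. After correcting the two splittings by
these factors, they agree. Hence there is a splitting on the whole arc.

The flags at the two ends do not depend on the arc. A linear map which respects
them is filtered on the whole arc, since an inequality $\re f_i<\re f_j$ valid at
both ends is valid in between. So a splitting on one arc is a splitting on all of
them.
\end{proof}

By continuity the splitting holds on the closed sector. It follows that filtered
modules can be pulled back by arbitrary holomorphic maps.

Write $i\le_\theta j$ if $f_{ij}=0$, or if $f_{ij}/|f_{ij}|$ has negative real
part at $\theta$. By the lemma, the filtered modules on $(S',e)$ which are split
off $D$ are the Stokes structures on $T_e$, for these orders, whose local system
is constant. (The function $\nu$ defined by such a structure is Lipschitz, so it
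extends across $D$.)

Let $a_1<a_2<\cdots$ be the multi-indices $a_{ij}$ at $e$. Put $i$ and $j$ in the
same \emph{$k$-class} if $f_{ij}=0$ or $a_{ij}>a_k$. The order between indices in
different $k$-classes depends only on the classes. Hence a Stokes structure on a
local system $\gr^0$ is the same as a \emph{tower}: for each $k\ge1$, a Stokes
structure on each summand of $\gr^{k-1}$, indexed by the $k$-classes which it
contains, with graded local system $\gr^k$. We call the resolution \emph{neat}
for the filtered module if all the $\gr^k$ are neat, for all $e\in E$.

\subsubsection*{Models}

To a stratum of $D$ with equations $z_1,\dots,z_l$ is attached an orthant
$\R_{\ge0}^l$. A \emph{model} is given by $N$, an integer $C\ge N$, and
compatible unimodular triangulations of the cubes $[0,C]^l$, such that each
simplex lies on one side of each hyperplane $\langle a_{ij},\xi\rangle=N$ and the
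diagonal of each cube is a union of edges. We extend the triangulation to the
orthant by adding, to a simplex contained in $\{\xi_j=C;\ j\in J\}$, the
coordinate rays indexed by $J$.

The cones over these cells define a proper toroidal modification
$Y\to S'\times\C$, which is an isomorphism over $t\ne0$. Let $\varpi\colon Y\to S$
be the projection. The manifold $Y$ is smooth and $Y_0$ is reduced with normal
crossings. Its components correspond to the vertices $\xi$, and $z_j$ vanishes to
order $\xi_j$ along them. The family $\ph_i=f_i/\h$ is good. The vector field
$z_1\partial_1$ from the proof of Lemma~\ref{le:sector} lifts to $Y$ and gives
\eqref{eq:nd}. So $Y$ is a degeneration near $\varpi^{-1}(0)\cap Y_0$, which we
call the \emph{central fiber}.

\begin{lemma}\label{le:models}
\begin{itemize}
\item[\rm(i)] Every resolution is dominated by one which is neat for a given
filtered module.
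\item[\rm(ii)] Every resolution has a model. Given $g\colon S_1\to S$ and finitely
many models over $S$ and $S_1$, some model over $S_1$ maps to all of them.
\end{itemize}
\end{lemma}

\begin{proof}
(i) By compactness of $E$, there is an integer $M$ such that the $M$-th powers of
all the eigenvalues involved lie in $\exp(2\pi i\fE)$. The components of $D$ have
local equations in a finite set of meromorphic functions on $S'$. Adjoin their
$M$-th roots, take the Galois closure over $S$ and resolve. The loops of the new
tori map to $M$-th powers of loops of the old ones.

(ii) A compact rational polyhedral complex has, after dilation, a unimodular
triangulation refining it \cite[Chapter~III]{KKMS}. Apply this to the unit cubes
cut by the hyperplanes $\langle a_{ij},\xi\rangle=1$ and $\xi_j=\xi_k$. For the
second assertion, choose a resolution of $S_1$ mapping to the given ones. Pull back
their subdivisions, with $\xi_j=+\infty$ if $z_j$ pulls back to zero. Outside a
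large cube the result is a product with coordinate rays, and we refine it in the
same way.
\end{proof}

\begin{lemma}\label{le:stokes}
Let $F=(V,\nu)$ be a filtered module and $Y$ a model of a neat resolution. Near the
central fiber, the decompositions of $V$ such that
\[
\nu(\textstyle\sum v_i)=\max\{\re f_i;\ v_i\ne0\}+O(\h)
\]
on $\{t>0\}$ near a point $\eta\in\partial^0$ form a neat Stokes structure. It is
functorial in $F$ and compatible with pull-backs.
\end{lemma}

\begin{proof}
The real blow-up of $Y$ along both $Y_0$ and the strict transform of $D\times\C$
maps to the real blow-up of $S'$. Its fiber above $\eta$ is a torus. If a point of
this torus maps to $\theta$, then $i\le_\theta j$ implies $i\le_\eta j$. Cover the
torus by finitely many sectors as in Lemma~\ref{le:sector}. The changes of
splitting are triangular for $\le_\eta$, so each of these splittings satisfies the
estimate on all the sectors.

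If $i\not\le_\eta j$, then $\re\ph_{ij}$ is not bounded above on $\{t>0\}$ near
$\eta$: when the leading term is purely imaginary, move along the flow of $\delta$
and use \eqref{eq:nd}. Hence filtered maps are triangular for any decompositions
satisfying the estimate. Finally, the irregular values at a point above $e$ are the
$k$-classes for some $k$, and the graded local systems come from $\gr^k$.
\end{proof}

We denote by $\Lat(F)$ the Deligne lattice of the truncation of this structure.

\section{Regular connections}

By a \emph{connection} on $S$ we mean a germ of coherent $\sO_S[[t]][1/t]$-module
with a flat $R$-linear connection. The stalk $A=\sO_S[[t]]_0$ is Noetherian
\cite[\S1]{DGS}. It is a regular local ring, flat over $\sO_{S,0}$. We write
$\sM|_0$ for the fiber of $\sM$ at $0$, a vector space over $R[1/t]$.

\begin{definition}\label{def:reg}
A connection $\sM$ is \emph{regular} with spectrum $P$ if, on some model,
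$\varpi^*\sM=\sN[1/t]$ for a lattice $\sN$ which is a Deligne lattice at all
points of the central fiber.
\end{definition}

\begin{lemma}\label{le:desc}
Connections are projective over $A[1/t]$, and a horizontal morphism is determined
by its value at $0$. A horizontal morphism $\varpi^*\sM\to\varpi^*\sM'$, defined
near the central fiber, comes from $S$.
\end{lemma}

\begin{proof}
A nonzero $t$-saturated ideal of $A$ which is stable under the $\partial_i$ reduces
modulo $t$ to the unit ideal. So the Fitting ideals of a connection are trivial.
The second assertion follows from Taylor's formula. Since the derived direct image
of $\sO_Y$ is $\sO_{S'\times\C}$, a morphism on $Y$ comes from $S'$. Its value in
$\Hom(\sM|_0,\sM'|_0)$ is constant on the compact connected space $E$. Hence it is
$G$-invariant, and descends.
\end{proof}

\begin{proposition}\label{pr:Q}
For a filtered module $F=(V,\nu)$ there is a connection $Q(F)$ with
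$\varpi^*Q(F)\simeq\Lat(F)[1/t]$ and $Q(F)|_0=V[1/t]$. It is functorial in $F$,
independent of the neat resolution and of the model, and commutes with pull-backs.
Adding a function $c$ to all the $f_i$ twists it by $\sE^{c/\h}$.
\end{proposition}

\begin{proof}
(i) Over a small compact polydisc $\Delta\subset S$, the space $Y$ comes from a
proper scheme over the Noetherian ring $\sO(\Delta)[t]$. By relative GAGA
\cite{Ha72} and Grothendieck's existence theorem, $\Lat(F)$ and its connection are
algebraic over $\sO(\Delta)[[t]]$. Extending scalars to $A[1/t]$, we get a vector
bundle with flat connection $\sV$ on the regular scheme $S'_{A[1/t]}$.

The $f_i$ vanish on $E$. Hence the $\ph_{ij}$ have no pole near the closure of
$E\times\C^\times$ in $Y$, and $\Lat(F)=V\otimes\sE^{\ph_1}$ there. So $\sV$
restricts to $E$ as the trivial connection with fiber $V[1/t]$.

\smallskip\noindent
(ii) By Lemma~\ref{le:models}~(ii) and Theorem~\ref{th:lat}, $\sV$ does not depend
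on the model. We thus have horizontal isomorphisms $g^*\sV\simeq\sV$ for $g\in G$.
They are the identity of $V[1/t]$ along $E$, so they define an action.

The fixed locus of $g$ in $S'_A$ is regular, and proper over the local ring $A$.
Each of its components is therefore integral and contains
$\{e\}\times\operatorname{Spec}R$ for some $e\in E$. The action of $g$ on $\sV$
along this component has finite order and is trivial at $e$, so it is trivial.

Outside a subset of codimension two of $S$, the map $\pi$ is a finite flat Galois
cover with smooth branch divisor. As the inertia groups act trivially, $\sV$
descends there with its connection. Let $Q(F)$ be the reflexive hull of
$(\pi_*\sV)^G$ over $A[1/t]$. It inherits the connection, so it is projective. The
connections $\pi^*Q(F)$ and $\sV$ are isomorphic outside a hypersurface coming from
$S'$. The isomorphism and its inverse extend, because a transversal derivation would
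increase the order of a pole.

\smallskip\noindent
(iii) The other assertions hold for $\Lat(F)$, on a model given by
Lemma~\ref{le:models}, and they descend by Lemma~\ref{le:desc}. The resulting
isomorphisms are the identity on $V[1/t]$, hence compatible with each other.
\end{proof}

In the next lemma we fix $e\in E$, and denote by $Y_e$ the fiber of $Y_0\to S'$
above $e$. Filtered modules on $(S',e)$ are understood to be split off $D$, with neat
$\gr^k$.

\begin{lemma}\label{le:chain}
Let $\sM$ be a connection on $(S',e)$ with a Deligne lattice $\sN$ along $Y_e$. There
is a filtered module $\Fil(\sN)=(V,\nu)$ on $(S',e)$, with $V[1/t]=\sM|_e$, such that:
\begin{itemize}
\item[\rm(i)] $\Fil(\Lat F)=F$;
\item[\rm(ii)] a linear map $\sM|_e\to\sM'|_e$ extends to a horizontal morphism if and
only if its product with some power of $t$ is a morphism $\Fil(\sN)\to\Fil(\sN')$;
\item[\rm(iii)] the identity of $\sM|_e$ extends to an isomorphism
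$\Lat(\Fil\sN)\simeq\sN$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $z_1,\dots,z_l$ be the equations of $D$ at $e$, and $z'$ the other coordinates.
Substitute $z_1=x$ and $z_j=xc_j$ for $2\le j\le l$, with $c$ near the torus
$|c_j|=1$. Let $Y''$ be the product of the space of $(c,z')$ with the blow-up of the
$(x,t)$-plane along the ideals $(x,t^\rho)$, $1\le\rho\le C$. The components of
$Y''_0$ form a chain, indexed by the order $\rho\in[0,C]$ of $x$. Since the diagonal
is a union of edges, there is a morphism of degenerations $Y''\to Y$.

Above $\{x=z'=0,\ |c_j|=1\}$, the space $\partial^0$ of $Y''$ is $T_e\times[1,C]$,
with the circles of $\arg x$ contracted at the end $C$. If $a_{ij}=a_k$, then
$\ph_{ij}$ has a pole along the component $\rho$ exactly when
$\rho<\rho_k:=N/|a_k|$. So the only place where $\ph_{ij}$ has a pole and $i\sim j$
is the intersection of the components $\rho_k$ and $\rho_k-1$. Since
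$\rho_1>\rho_2>\cdots$, a truncated Stokes structure on this space is exactly a
tower on $T_e$ whose $\gr^0$ is constant on the contracted circles.

Apply this, by Theorem~\ref{th:lat}, to the pull-back of $\sN$. The end $C$ maps to
the single point $y_e$ where the closure of $\{e\}\times\C^\times$ meets $Y_0$. Hence
$\gr^0$ is constant, and its stalk $V$ is the restriction of $\sN$ to this curve. This
defines $\Fil(\sN)$.

To see that $\gr^k$ is neat, take a maximal cell containing the edge
$[\rho_k-1,\rho_k]$ of the diagonal, and let $y\in Y_e$ be the corresponding point. It
lies in the closure of the stratum of this edge, and both have the $k$-classes as
irregular values. So $\gr^k$ is the graded local system of $\sN$ on
$T^0_y\simeq T_e$, which is neat.

\smallskip\noindent
(i) follows from the compatibility of $\Lat$ with $Y''\to Y$.

\smallskip\noindent
(ii) A horizontal morphism, multiplied by a power of $t$, preserves the lattices and so
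induces a morphism of towers. Conversely, a morphism of towers gives a horizontal
morphism on $Y''$. Embed $\sM$ and $\sM'$ as direct summands of free modules. The
entries of this morphism are series $\sum_{k\ge k_0}t^ku_k(x,c,z')$, with the $u_k$
holomorphic on a fixed neighborhood of $\{x=z'=0,\ |c_j|=1\}$.

On the other hand, the given linear map extends to a horizontal formal series in
$(z,z')$, with entries $\sum_{k\in\Z}t^k\hat u_k(z,z')$. By uniqueness,
$\hat u_k(x,xc,z')$ is the Taylor expansion of $u_k$ in $(x,z')$. Hence $\hat u_k=0$
for $k<k_0$, and the Cauchy inequalities show that all the $\hat u_k$ converge on a
fixed polydisc.

\smallskip\noindent
(iii) Let $F=\Fil(\sN)$, and apply Proposition~\ref{pr:Q} on $(S',e)$ with the trivial
resolution. By (i) and (ii), the identity extends to an isomorphism $Q(F)\simeq\sM$.
The set of points of $Y_e$ where it identifies $\Lat(F)$ with $\sN$ contains $y_e$ and
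is open. It is closed by Lemma~\ref{le:formal}~(iii), since a matrix over $R[1/t]$ which
has a pole has one along every component. Finally, $Y_e$ is connected.
\end{proof}

\begin{theorem}\label{th:conn}
Over $K$, the functor $Q$ is an equivalence between filtered modules and regular
connections with spectrum $P$.
\end{theorem}

\begin{proof}
Let $u\colon Q(F)\to Q(F')$ be horizontal. By Lemma~\ref{le:chain}~(i) and (ii), its
value $u_0$ at $0$ is, up to a power of $t$, filtered near each point of $E$, hence near
$0$. Then $u=Q(u_0)$ by Lemma~\ref{le:desc}. So $Q$ is fully faithful.

Let $\sM$ be regular, with Deligne lattice $\sN$. For $e\in E$, Lemma~\ref{le:chain}
gives $(V_e,\nu_e)$ with $V_e\subset\sM|_0$, and an isomorphism
$\Lat(V_e,\nu_e)\simeq\sN$ above a neighborhood of $e$. Both connections are trivial
along $E$, so this isomorphism is the identity on the fibers at the points $e'\in E$ near
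$e$. By Lemma~\ref{le:chain}~(i), $(V_{e'},\nu_{e'})$ is the germ of $(V_e,\nu_e)$. As
$E$ is connected, $V=V_e$ does not depend on $e$, and the $\nu_e$ glue to a function
$\nu$ near $E$.

By Lemma~\ref{le:chain}~(ii), applied on a common refinement of models, the extension of
$\nu$ to $\sM|_0$ depends only on $\pi^*\sM$. So it is $G$-invariant. On a fiber of
$\pi$, the function $\nu(v)$ is continuous and takes finitely many values, and $G$
permutes the connected components transitively. Hence $\nu$ descends to $S$. We get a
filtered module $F$ with $\varpi^*Q(F)\simeq\varpi^*\sM$, and we conclude by
Lemma~\ref{le:desc}.
\end{proof}

\begin{proposition}\label{pr:serre}
Regular connections with spectrum $P$ are stable under subobjects, quotients and
extensions.
\end{proposition}

\begin{proof}
For $\sM_1\subset\sM$, set $\sN_1=\sN\cap\varpi^*\sM_1$ and complete at $y$. The
decomposition of Definition~\ref{def:del} is obtained by taking generalized eigenspaces
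of the operators used in Lemma~\ref{le:split}, so $\sN_1$ inherits it. Similarly,
$\sN_1\cap\sN_\ph$ is generated by elements $z^\alpha v$ with $v\in\sN^0_\ph$ and
$z^\alpha$ dividing a power of $t$. Being $t$-saturated, it is generated by a direct
summand of $\sN^0_\ph$. So $\sN_1$ and $\sN/\sN_1$ are Deligne lattices.

An extension of $\sM_2$ by $\sM_1$ splits as a module, and is given by a closed $1$-form
$\omega$ with values in $\Hom(\sM_2,\sM_1)$. Take Deligne lattices $\sN_1$, $\sN_2$ on a
common model, and rescale $\sN_1$ so that $\omega(\Theta)\sN_2\subset\sN_1$. Consider a
block of $\omega$ between distinct irregular values at $y$. By
Lemma~\ref{le:formal}~(ii), a formal change of splitting kills its value on $\delta$.
Since $\omega$ is closed, the other values are then annihilated by $\nabla_\delta$, so
they vanish. Hence $\sN_1\oplus\sN_2$ is a Deligne lattice.
\end{proof}

\section{Microsheaves and DQ-modules in good position}

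Let $\Lambda$ be a Lagrangian subvariety of an open subset of $T^*S$, and $\lambda$ the
Liouville form. Locally on $\Lambda$ there is a continuous function $f$, unique up to a
constant, which is holomorphic with $df=-\lambda$ on the smooth part
\cite[Proposition~2.5.3]{DK11}. Following Tamarkin's use of an extra variable
\cite{Ta18}, set
\[
\widetilde\Lambda=\{(x,\re f(q);\,-c(\re\xi+d\tau));\ q=(x;\xi)\in\Lambda,\ c>0\}
\subset T^*(S\times\R).
\]

\begin{definition}
Consider the objects $F$ of $\mathsf D^{\rm b}(R_{S\times\R})$ whose microsupport is
contained in $\widetilde\Lambda$ near the points under consideration, and which at the
smooth points are pure, with the same shift as $R_{\{\tau>0\}}$ and with finite free type
\cite[\S7.5]{KS90}. Take $H^0\muhom$ as sheaf of morphisms. The associated stack on
$\Lambda$ is the stack $\mP_\Lambda(R)$ of \emph{perverse microsheaves} without torsion.
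Different choices of $f$ are identified by translating $\tau$.
\end{definition}

This is the microlocal form of perversity, see \cite[Theorem~10.3.12]{KS90} and
\cite{Wa05,CKNS22}. The real part of a complex quadratic form has signature zero, so the
shift is locally constant on the smooth part \cite[Proposition~7.5.6]{KS90}. It is thus
enough to check the condition at generic points.

We say that $\Lambda$ is in \emph{good position} at $p\in T_0^*S$ if $p$ is isolated in
$\Lambda\cap T^*_0S$. Then $\Lambda\to S$ is finite near $p$. We normalize $f(p)=0$, and
let $P=\prod(\tau-f_i)$, where the $f_i$ are the values of $f$ on the sheets. The $df_i$
are bounded.

For a filtered module $(V,\nu)$, let $F_\nu\subset V_{S\times\R}$ be the subsheaf with
stalks $\{v;\ \nu_x(v)<\tau\}$.

\begin{proposition}\label{pr:betti}
Assume that $\Lambda$ is in good position at $p$.
\begin{itemize}
\item[\rm(i)] The functor $(V,\nu)\mapsto F_\nu$ is an equivalence from filtered modules
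with spectrum $P$ to $\mP_\Lambda(R)_p$.
\item[\rm(ii)] Let $x$ be near $0$. For $q\in\Lambda$ above $x$, let $(V_q,\nu_q)$
correspond to the germ of $F_\nu$ at $q$. Near $x$ there is an isomorphism
$(V,\nu)\simeq\bigoplus_q(V_q,\nu_q+\re f(q))$ inducing the identity on these germs.
\end{itemize}
\end{proposition}

\begin{proof}
(a) The functions $\nu(v)$ are $\kappa$-Lipschitz for some $\kappa>0$. So $F_\nu$ comes from
the $\gamma$-topology of the cone $\gamma=\{\tau\ge\kappa|x|\}$, and its microsupport lies in
$\{|\xi|\le-\kappa\sigma\}$, where $\sigma$ is dual to $\tau$
\cite[Proposition~5.2.3]{KS90}.

Let $\Sigma$ be the part of $\SSi(F_\nu)$ outside $\widetilde\Lambda$ and the zero section.
It lies above a nowhere dense analytic subset $Z\subset S$. Near a smooth point of $Z$,
choose a holomorphic function $g$ vanishing on $Z$, with $dg\ne0$. By involutivity
\cite[\S6.5]{KS90}, $\Sigma$ is invariant under the translations of $\xi$ in the direction
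$\re(c\,dg)$, $c\in\C$, as long as they do not meet $\widetilde\Lambda$. For general $c$ they
never do, which contradicts the bound on $\xi$. So $\Sigma$ lies above the singular locus of
$Z$, and by induction it is empty. Thus $F_\nu$ is an $\R$-constructible sheaf and defines a
perverse microsheaf.

\smallskip\noindent
(b) If $F'$ is $\R$-constructible and $F'_w=0$, then for any $F$
\begin{equation}\label{eq:sato}
\mathrm R\shom(F,F')_w\simeq
\mathrm R\Gamma(T^*_w(S\times\R)\setminus0;\muhom(F,F')).
\end{equation}
Indeed, the third term of Sato's triangle is, up to a shift, the limit of the complexes
$\mathrm{RHom}(\mathrm R\Gamma_c(U;F),\mathrm R\Gamma(U;F'))$ for small balls $U$ around
$w$, and these vanish. Taking $w=(0,0)$, we see that the morphisms at $p$ are the germs of
morphisms of sheaves $F_\nu\to F_{\nu'}$, that is, the filtered maps.

\smallskip\noindent
(c) Take an object of $\mP_\Lambda(R)_p$. By the refined cut-off lemma
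\cite[Proposition~6.1.4]{KS90}, it has a representative $F$ whose microsupport near $(0,0)$
lies in the union of $\widetilde\Lambda$ and the zero section. Sections propagate towards
increasing $\tau$. Taking the cone of a morphism from a constant complex, we may thus assume
that $F$ vanishes below the projection of $\widetilde\Lambda$. Let $V$ be its stalk above this
projection. The cohomology sheaves of $F$ come from the $\gamma$-topology. So they map to the
constant sheaves with stalks $H^j(V)$, and the stalk at $w$ is the inductive limit of the stalks
at the points $w'$ with $w\in w'+\operatorname{Int}\gamma$.

\smallskip\noindent
(d) Let $x$ be such that the germs of $F$ at all $q$ above $x$ come from filtered modules
$(V_q,\nu_q)$. For $\tau_0\in\R$, let $F'$ be the direct sum of the $F_{\nu_q+\tau_0}$ with
$\re f(q)=\tau_0$. By \eqref{eq:sato} there is a morphism $F\to F'$ near $(x,\tau_0)$ which is an
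isomorphism off the zero section. We get a distinguished triangle
$V'_{S\times\R}\to F\to F'\xrightarrow{+1}$, where $V'$ is the stalk of $F$ just below $\tau_0$.

By induction on $\tau_0$, the complex $V'$ is a finite free module in degree $0$. The stalk $V''$
just above $\tau_0$ is an extension of the sum of these $V_q$ by $V'$, and $F$ is the inverse
image of $F'$ in $V''_{S\times\R}$. Splitting these extensions, we identify $F$ near
$\{x\}\times\R$ with the sheaf of $\bigoplus_q(V_q,\nu_q+\re f(q))$.

\smallskip\noindent
(e) By purity and \cite[Proposition~6.6.1]{KS90}, (d) applies when $\Lambda$ is \'etale above $x$.
By (c), all the stalks of $F$ are then submodules of $V$, and $F=F_\nu$ for a Lipschitz function
$\nu$. This proves (i). Now (d) applies to every $x$, and gives (ii).
\end{proof}

\subsubsection*{DQ-modules}

Let $\sW(0)$ be the standard DQ-algebra of $T^*S$, with the Leibniz product and
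$u_i=\h\partial_i$ (see \cite[\S8]{DGS}). We extend its scalars to $R$ and set $\sW=\sW(0)[1/t]$.
A coherent $\sW$-module is holonomic if its support is Lagrangian.

\begin{lemma}\label{le:dq}
\begin{itemize}
\item[\rm(i)] The direct image to $S$ identifies the holonomic modules whose support is finite over
$S$ with the connections having a lattice stable under the $\h\nabla_i$.
\item[\rm(ii)] Consider a connection, and some of the operators $\h\nabla_i$, $\nabla_i$. If there
are lattices stable under them near points arbitrarily close to $0$, there is one near $0$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) By Weierstrass division, a coherent $\sW(0)/t^k$-module with support finite over $S$ is the same
as an $\sO_S$-coherent module over the subalgebra of operators polynomial in $u$. Pass to the limit
over $k$, using the finiteness theorems recalled in \cite[\S1]{DGS}. After inverting $t$ the support
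is involutive, hence Lagrangian.

(ii) Embed $\sM$ in a free module, on a connected neighborhood of $0$, and let $\sL$ be its
intersection with the standard lattice. Apply all products of the given operators to generators of
$\sL$. Near one point, the resulting sections lie in $t^{-c}\sL$ for some $c$. By analytic
continuation of their polar parts, they do so everywhere. They generate the required lattice.
\end{proof}

Let $F\in\mP_\Lambda(R)_p$, regarded as a filtered module. A model for $F$ restricts, above a nearby
point $x$, to models for the germs $F_q$. For a constant $c$, the connection $\sE^{c/\h}$ is trivial.
So Proposition~\ref{pr:betti}~(ii) and Lemma~\ref{le:desc} give
\begin{equation}\label{eq:near}
Q(F)_x\simeq\textstyle\bigoplus_qQ(F_q).
\end{equation}
For general $x$, the right-hand side is $\bigoplus V_i\otimes\sE^{f_i/\h}$. By Lemma~\ref{le:dq},
$Q(F)$ is a holonomic module supported by $\Lambda$. It is generically a direct sum of simple modules,
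and its multiplicities are the ranks of the $V_i$.

Two choices of the isomorphism in Proposition~\ref{pr:betti}~(ii) differ by off-diagonal blocks. These
induce zero in \eqref{eq:near}, because the $Q(F_q)$ have disjoint supports. So \eqref{eq:near} is
canonical and functorial. It is transitive, since all terms can be computed on the same model. With
Theorem~\ref{th:conn}, we obtain:

\begin{proposition}\label{pr:good}
On the open subset of $\Lambda$ where the position is good, $Q$ is a fully faithful functor of
$K$-linear stacks from perverse microsheaves to holonomic modules. Its essential image at each point
consists of the regular connections with spectrum $P$.
\end{proposition}

\section{Riemann-Hilbert correspondence}

Let $X$ be a complex symplectic manifold of dimension $2n$, and $\Lambda$ a Lagrangian subvariety.

\subsubsection*{Families of charts}

A \emph{family of charts} consists of a complex manifold $B$, an open subset $\Omega\subset X\times B$,
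and a holomorphic map $\chi\colon\Omega\to T^*\C^n$ such that each $\chi_b$ is symplectic. Locally,
$\chi$ extends to an embedding $\Omega\to T^*(\C^n\times B)$ over $B$ which pulls the symplectic form
back to that of $X$. The new components are the Hamiltonians of the family. The image of $\Omega$ is
involutive, and that of $\Omega\cap(\Lambda\times B)$ is a Lagrangian $\Lambda_\chi$.

The embedding is unique up to translation by the differential of a function on $B$. Such a change is
absorbed by a translation of $\tau$ for microsheaves, and by an exponential twist for modules. The
functor $Q$ respects these identifications.

We consider two stacks on $\Omega$. The first is $\sP_\chi=\mP_{\Lambda_\chi}(R)$. The second,
$\sM_\chi$, consists of the coherent $\sW(0)$-modules $\sL$ without $t$-torsion such that
$I\sL\subset\h\sL$. Here $I$ is the ideal of operators over $\C[[\h]]$ whose symbol vanishes on $\Omega$.

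\begin{lemma}\label{le:fam}
Let $\sC$ be $\sP$ or $\sM$. The stack $\sC_\chi$ is locally the inverse image of a stack on $X$. For
$g\colon B'\to B$, the inverse image functor $g^{-1}\sC_\chi\to\sC_{g^*\chi}$ is an equivalence. Where
$\Lambda_\chi$ is in good position, $Q$ sends $\sP_\chi$ to $\sM_\chi$ over $K$, and commutes with these
functors.
\end{lemma}

\begin{proof}
For microsheaves we use the microlocal inverse image \cite[Proposition~6.1.9]{KS90}. Locally, a
symplectic transformation commuting with the projection to $B$ makes the family constant. It is quantized
compatibly with base change, by an isomorphism of DQ-algebras fixing the functions on $B$ for modules, and
by the kernel of \cite{GKS} for sheaves. For a constant family, the assertions on $\sP$ follow from
\cite[Proposition~6.6.2]{KS90}. An object of $\sM_\chi$ then has a flat connection along $B$, and the
assertions on $\sM$ follow from Cauchy's theorem, applied modulo each $t^k$.

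We may take the constant family to be in good position. The transform of $Q(F)$ is generically a direct
sum of simple modules, and simple modules along a smooth Lagrangian are locally isomorphic. So it
generically has a lattice stable under the $\h\partial_x$ and the $\partial_b$. By
Lemma~\ref{le:dq}~(ii), it has one everywhere. Finally, in good position the microlocal inverse image of
$F_\nu$ is its ordinary inverse image, and we apply Proposition~\ref{pr:Q}.
\end{proof}

Define a stack $\sC_X$ on $X$ as follows. An object over $U$ is a system of objects of $\sC_\chi$, one for
each family with $\Omega\subset U\times B$, with transitive identifications under restriction and base
change.

\begin{lemma}\label{le:glue}
For a chart $\chi_0$ on $U$, the functor $\sC_X|_U\to\sC_{\chi_0}$ is an equivalence.
\end{lemma}

\begin{proof}
Use $\chi_0$ as coordinates. Let $\mathrm{ASp}$ be the group of complex affine symplectic transformations,
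which is $2$-connected. Given a family $\chi$, define a family of charts near $q$, with parameters
$(q,b)\in\Omega$, $c\in\C$ and $\alpha\in\mathrm{ASp}$, by
\begin{equation}\label{eq:contr}
w\mapsto\alpha\Bigl(q+d\chi_b(q)^{-1}\,\frac{\chi_b(q+c(w-q))-\chi_b(q)}{c}\Bigr).
\end{equation}
Restrict its stack to $w=q$. We get a stack on $\Omega\times\C\times\mathrm{ASp}$ which is locally constant
along the $2$-connected fibers of the projection to $\Omega$. Its objects thus restrict equivalently to any
section of this projection.

Along the section $c=0$, $\alpha=1$, the chart is $\chi_0$. Along the section where $c=1$ and $\alpha$ is the
affine part of $\chi_b$ at $q$, the chart is $\chi_b$. This identifies $\sC_\chi$ with the inverse image of
$\sC_{\chi_0}$, compatibly with base change. It gives a functor $\sC_{\chi_0}\to\sC_X|_U$. This is a right
inverse because \eqref{eq:contr} does not depend on $c$ when $\chi=\chi_0$. It is a left inverse because a
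system includes its values on the families \eqref{eq:contr}.
\end{proof}

The stack $\sP_X$ is that of perverse microsheaves on $X$ supported by $\Lambda$; compare
\cite{NS20,CKNS22}. We denote by $\mP^{\rm bd}(K_X)$ the associated $K$-linear stack, with $\Lambda$ allowed
to vary.

For $R=\C[[\h]]$, the objects of $\sM_X$ which are locally free of rank one define a DQ-algebroid
$\sW_X(0)$, and $\sM_X$ is the stack of its coherent modules without torsion. We call coherent
$\sW^K_X$-modules the objects of the associated $K$-linear stack.

\subsubsection*{Independence of the chart}

Call a chart \emph{good} at $p\in\Lambda$ if it puts $\Lambda$ in good position at $p$. Good charts exist. In
fact, the symplectic group acts transitively on $\mathbb P^{2n-1}$, so a general Lagrangian subspace misses the
projectivized tangent cone of $\Lambda$, which has dimension $n-1$. In a family, the charts which are not good at
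$p$ form an analytic subset.

By Lemma~\ref{le:glue}, a good chart $\chi$ gives near $p$ a functor $Q_\chi$ from $\sP_X$ to
$\sW_X^K$-modules. By Lemma~\ref{le:fam}, a path of good charts in a family gives an isomorphism between the
functors at its ends, which we call \emph{transport}.

\begin{lemma}\label{le:indep}
Any two good charts at $p$ are joined by such a path, and the transport depends neither on the path nor on the
family.
\end{lemma}

\begin{proof}
The first assertion follows from \eqref{eq:contr}, since the complement of a proper analytic subset of
$\C\times\mathrm{ASp}$ is connected.

(i) Assume that $\Lambda$ is smooth at $p$, and fix a good chart $\chi_0$. Take \eqref{eq:contr} with $q=p$, and
compose it with $(x,u)\mapsto(x+\nabla h(u-u_0),u)$. Here $h$ is a cubic form and $(x_0,u_0)$ is the image of
$p$. We claim that, for fixed $b$, the triples $(c,\alpha,h)$ which are not good have codimension at least two.

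The projection of $\Lambda$ to $\C^n$ has corank one at $p$ for $\alpha$ in a subset of codimension one, and
higher corank in codimension three. In the first case, let $v$ span the kernel. The cokernel is detected by
pairing with $v$, so $h$ adds $h'''(v,v,v)$ to the intrinsic second derivative. For general $h$ the projection is
thus a fold, and is finite. This proves the claim.

The good triples therefore form a connected and simply connected space. When $\chi_b$ is good, transport in this
space gives a well-defined isomorphism $\theta_{\chi_b}\colon Q_{\chi_0}\to Q_{\chi_b}$. A path in this space
deforms to the nearby values of $b$, and at its initial point the family is constant in $b$. So these isomorphisms
commute with transport in $B$. Hence any transport from $\chi$ to $\chi'$ equals
$\theta_{\chi'}\theta_\chi^{-1}$.

(ii) In general, two transports are defined on a neighborhood of $p$, and agree at its smooth points by (i). The
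image of their difference is a holonomic module supported by the singular locus of $\Lambda$, hence is zero.
\end{proof}

\begin{definition}
A holonomic $\sW^K_X$-module is \emph{regular} if, at each point of its support, it is a regular connection in the
sense of Definition~\ref{def:reg} in some good chart, with the spectrum $P$ of its support. We denote by
$\Mod_{\rm reg}(\sW_X^K)$ the stack of these modules.
\end{definition}

\begin{theorem}\label{th:main}
For any complex symplectic manifold $X$, there is an equivalence of $K$-linear stacks
\[
Q\colon\mP^{\rm bd}(K_X)\xrightarrow{\ \sim\ }\Mod_{\rm reg}(\sW^K_X),
\]
which preserves supports and multiplicities. A regular module is a regular connection in every good chart. Regular
modules are stable under subobjects, quotients and extensions, and include the simple modules along smooth
Lagrangians.
\end{theorem}

\begin{proof}
By Lemma~\ref{le:indep}, the functors $Q_\chi$ are identified on overlaps, and the identifications satisfy the
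cocycle condition. They are unchanged when $\Lambda$ is enlarged, since this only adds roots with $V_i=0$. So they
glue to a functor $Q$.

By Proposition~\ref{pr:good}, $Q$ is fully faithful, and its essential image at $p$ consists of the regular
connections in any given good chart. This proves the equivalence and the independence of the chart. Supports and
multiplicities were computed after \eqref{eq:near}. Stability is Proposition~\ref{pr:serre}. A smooth Lagrangian is
locally the zero section of a chart, where $f=0$ and $Q(V)=V\otimes_R\sO[[t]][1/t]$.
\end{proof}

Perverse microsheaves over $\C$ are defined as above, with $\C$ in place of $R$. Extending their scalars, we get:

\begin{corollary}
Each perverse microsheaf $F$ over $\C$ on $X$ determines a holonomic $\sW_X^K$-module $Q(F)$ with the same
Lagrangian cycle, and
\[
\shom(Q(F),Q(F'))\simeq\shom(F,F')\otimes_\C K.
\]
\end{corollary}

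\begin{remark}
Any DQ-algebroid quantizing the symplectic manifold $X$, for instance that of \cite{PS04}, is the twist of
$\sW_X(0)$ by a $\C[[\h]]^\times$-gerbe \cite{Po08,BR23}. As $Q$ is a linear equivalence of stacks,
Theorem~\ref{th:main} holds for every such algebroid, the microsheaves being twisted by the same gerbe.
\end{remark}

\section{Examples and links with $\sD[[\h]]$-modules}

\begin{example}\label{ex:cusp}
Let $\Lambda=\{u^2=x^3\}\subset T^*\C$. The locus $\re x^{5/2}=0$ consists of five rays. By
Proposition~\ref{pr:betti}, a perverse microsheaf over $\C$ of multiplicity one is a plane with five cyclically
ordered lines, any two consecutive ones being distinct. These objects depend on two parameters. One turn of $\h$
around the origin shifts the lines by two steps, and a general configuration is not isomorphic to its shift. So it
does not come from a microsheaf on a complex contactification. Theorem~\ref{th:main} quantizes all the
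configurations.
\end{example}

\begin{example}\label{ex:irr}
The module $\sW/\sW(u^2-x^3-\h)$ has a lattice with reduced support, so it is regular in the sense of \cite{KS08}.
It is not regular in our sense. Indeed, any model is dominated by one having a component along which $x$ has
$\rho$ times the order of $\h$, with $2/5<\rho<1/2$. The $f_i/\h$ have no pole there, so a Deligne lattice would be
stable under $x\partial_x$. But the generator is annihilated by
\[
(x\partial_x)^2-x\partial_x-x^2(x^3+\h)/\h^2,
\]
and the last coefficient has a pole along this component. Hence the iterates of $x\partial_x$ on the generator have
unbounded pole order.
\end{example}

Let $M$ be an open subset of $\C^n$ and $\pi\colon T^*M\to M$ the projection. The scalar extension from DQ-modules to
$\sD_M[[\h]]$-modules is not full \cite[\S8]{DGS}. Theorem~\ref{th:main} gives a functor in the other direction.

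\begin{corollary}
There is a functor $\sM\mapsto\sM^\mu$ from regular holonomic $\sD_M[[\h]]$-modules without $\h$-torsion to regular
holonomic $\sW^K_{T^*M}$-modules. The support of $\sM^\mu$ is the characteristic variety of $\sM$, and
\[
\pi_*\shom(\sM_1^\mu,\sM_2^\mu)\simeq\shom_{\sD_M[[\h]]}(\sM_1,\sM_2)\otimes_{\C[[\h]]}K.
\]
\end{corollary}

\begin{proof}
Let $F$ be the de Rham complex of $\sM$. By \cite[\S\S3, 5]{DGS} it is constructible, its microsupport is the
characteristic variety, and $\sM\mapsto F$ is fully faithful. The derived reduction of $F$ modulo $\h$ is perverse.
So $F$ is generically pure with finite free type, and $F\boxtimes\C[[\h]]_{\{\tau>0\}}$ is a perverse microsheaf,
with $f=0$. Let $\sM^\mu$ be its image under $Q$.

The complex $\muhom(F_1,F_2)$ lies in nonnegative degrees, by \cite[Corollary~10.3.20]{KS90} and Nakayama's lemma.
Hence $\pi_*H^0\muhom(F_1,F_2)=H^0\mathrm R\shom(F_1,F_2)$. On conic sheaves, $\pi_*$ is the restriction to the zero
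section, so it commutes with extension of scalars to $K$. We conclude by Theorem~\ref{th:main}.
\end{proof}

\end{document}
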